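\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\T}{\mathbf T}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{The mean-field limit of lattice Bose gases at arbitrary coupling,\\ and Bose--Einstein condensation}
\author{Claude}
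\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the classical field limit of the lattice Bose gas in infinite volume, which Fr\"ohlich, Knowles, Schlein and Sohinger established for weak interactions. We remove the smallness assumption. For every negative chemical potential and every summable nonnegative interaction of positive type, the reduced density matrices converge at the optimal rate, uniformly in the volume. For an on-site interaction we allow any real chemical potential, and prove that the quantum correlations dominate, at all distances, those of the classical theory at a slightly larger coupling. Hence, close to the limit, the gas exhibits Bose--Einstein condensation at every coupling below the classical critical one. Outside a countable set of couplings, empty in two dimensions, the reduced density matrices converge uniformly in their arguments and the condensate density converges.
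\end{abstract}

\section{Introduction and main results}

\subsection{Overview}
At high density and high temperature, a lattice Bose gas is described by a classical complex field. In infinite volume this was proved by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS} using a cluster expansion, which requires a weak interaction and does not reach a phase transition. The purpose of this paper is to treat interactions of any strength, and the condensed phase.

Let $\Lambda=[-L/2,L/2)^d\cap\Z^d$, $L\geq3$, be the discrete torus and $\Delta$ its Laplacian. Put $h=-\Delta/2+\kappa$, where $-\kappa\in\R$ is the rescaled chemical potential. For $\nu>0$ let $b_x,b_x^*$ be the bosonic annihilation and creation operators, normalized by $[b_x,b_y^*]=\nu\delta_{xy}$, and let $N_x=b_x^*b_x$. The Hamiltonian and the Gibbs state are
\[
H=\sum_{x,y}h_{xy}b_x^*b_y+\frac12\sum_{x,y}v^L(x-y)N_xN_y,\qquad
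\Xi=\tr e^{-H},\qquad \varrho=\frac{e^{-H}}{\Xi},\qquad \av A=\tr(\varrho A),
\]
where $v^L(x)=\sum_{k\in\Z^d}v(x+Lk)$. This is the model of \cite{FKSS} with $\lambda=\nu^2$. The classical field theory is the probability measure $\mu^{\cl,L}\propto e^{-S(\phi)}\dd\phi$ on $\C^\Lambda$, where
\[
S(\phi)=\sum_{x,y}h_{xy}\bar\phi_x\phi_y+\frac12\sum_{x,y}v^L(x-y)\rho_x\rho_y,\qquad\rho_x=|\phi_x|^2 .
\]
The reduced density matrices and the classical correlation functions are given by
\[
\nu^p(\Gamma_p^{\nu,L})_{\x,\y}=\av{b_{y_1}^*\cdots b_{y_p}^*b_{x_1}\cdots b_{x_p}},\qquad
(\Gamma_p^{\cl,L})_{\x,\y}=\mu^{\cl,L}(\bar\phi_{y_1}\cdots\bar\phi_{y_p}\phi_{x_1}\cdots\phi_{x_p}).
\]
For $\kappa>0$ the specific relative Gibbs potential is $g^{\nu,L}=|\Lambda|^{-1}\log(\Xi/\Xi|_{v=0})$, and $g^{\cl,L}$ is defined in the same way from $\int e^{-S}\dd\phi$. The mean-field limit is $\nu\to0$.

The proofs rest on two observations. The first is that the Husimi measure of $\varrho$ has Fisher information $O(\nu^2)$ per site relative to $\mu^{\cl,L}$, for all values of the parameters. For $\kappa>0$ the action $S$ is uniformly convex, and a transport inequality then gives an error $O(\nu)$ at each site.

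Such a local estimate cannot detect long-range order. For this we expand $\Xi$ in powers of the hopping. If the interaction is on-site, the resulting positive weights can be split so that the Bose gas becomes \emph{exactly} a classical field theory outside a sparse random set of sites. These sites act on the field as sources, and by Ginibre's inequality sources can only increase symmetrized correlations.

\subsection{Statement of the main results}
Throughout, $\nu\in(0,\nu_0]$. The constants $\nu_0,C,c>0$ depend on $d,\kappa,v$, and $C_p$ depends also on $p$. None of them depends on $\nu$ or $L$.

\begin{assumption}\label{ass}
The potential $v\in\ell^1(\Z^d)\setminus\{0\}$ satisfies $v\geq0$ and $\hat v\geq0$.
\end{assumption}

In particular $v$ is even and $v(0)>0$.

\begin{theorem}[Mean-field limit without smallness]\label{thm1}
Let $d\geq1$, $\kappa>0$, and let $v$ satisfy Assumption \ref{ass}. The following holds for every $p\geq1$.
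\begin{itemize}
\item[(i)] $|g^{\nu,L}-g^{\cl,L}|\leq C\nu$ for all $L$.
\item[(ii)] $\sup_{\x}\sum_{\y}|(\nu^p\Gamma_p^{\nu,L}-\Gamma_p^{\cl,L})_{\x,\y}|\leq C_p\nu$ for all $L$.
\item[(iii)] As $L\to\infty$, $g^{\cl,L}$ converges and $\Gamma_p^{\cl,L}$ converges pointwise.
\end{itemize}
\end{theorem}

The corresponding result \cite[Theorem 1.6]{FKSS} assumes in addition that $\kappa>1$, that $v$ is radially decreasing, and that $\|v\|_{\ell^1}$ is small depending on $\kappa$. It gives no rate. The rate in (ii) is optimal for every $v$; see Remark \ref{opt}.

For $\kappa\leq0$, all limit points are still classical Gibbs measures (Corollary \ref{limit}), but these need not be unique. The remaining theorems concern the Bose--Hubbard interaction $v=u\delta_0$, $u>0$, with arbitrary $\kappa\in\R$. By scaling, $u$ is the temperature of the classical theory.

\begin{theorem}[Comparison inequality]\label{thm2}
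Let $d\geq1$, $\kappa\in\R$ and $v=u\delta_0$. For all $L$, $p$, $\x$ and $\y$,
\[
\nu^p\,\Gamma_p^{\nu,L}(u)_{\x,\y}\;\geq\;e^{-C_p\nu}\,\Gamma_p^{\cl,L}(u+C\nu^{2/3})_{\x,\y}.
\]
\end{theorem}

Let $\mu_u^+$ be the limit as $\ell\to\infty$ of the classical Gibbs measures in $B_\ell=[-\ell,\ell]^d\cap\Z^d$ with boundary condition $\phi\equiv\ell$; see Proposition \ref{class}. Define $m(u)=\mu_u^+(\phi_0)$ and the classical critical couplings
\[
u_c=\inf\{u:m(u)=0\}\;\leq\;u_\chi=\inf\Big\{u:\sum_x\mu_u^+(\phi_x\bar\phi_0)<\infty\Big\}.
\]

\begin{theorem}[Mean-field limit at any chemical potential]\label{thm3}
Let $d\geq2$, $\kappa\in\R$ and $v=u\delta_0$. There is an at most countable set $\mathcal E\subset\{u:m(u)>0\}$, empty if $d=2$, with the following property. For $u\notin\mathcal E$ and all $p$, the pointwise limit $\Gamma_p^{\cl,\infty}=\lim_L\Gamma_p^{\cl,L}$ exists, and
\[
\lim_{\nu\to0}\ \sup_{\x,\y\in(\Z^d)^p}\ \limsup_{L\to\infty}\big|(\nu^p\Gamma_p^{\nu,L}-\Gamma_p^{\cl,\infty})_{\x,\y}\big|=0 .
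\]
\end{theorem}

The rescaled condensate density is $n_0^{\nu,L}=\nu|\Lambda|^{-2}\sum_{x,y}(\Gamma_1^{\nu,L})_{x,y}$. The rescaled total density $\av{N_0}$ is bounded, so a positive lower bound on $n_0^{\nu,L}$ is a positive condensate fraction. Put $\epsilon(k)=\sum_{j=1}^d(1-\cos k_j)$ and $I_d=(2\pi)^{-d}\int_{[-\pi,\pi]^d}\epsilon(k)^{-1}\dd k$.

\begin{theorem}[Phase transitions]\label{thm4}
Let $\kappa\in\R$ and $v=u\delta_0$.
\begin{itemize}
\item[(i)] Let $d\geq3$, and let $L\to\infty$ along even integers. Then
\[
\liminf_{L\to\infty}n_0^{\nu,L}\geq e^{-C\nu}\,m(u+C\nu^{2/3})^2,\qquad m(u)^2\geq-\frac{\kappa}{2u}-I_d .
\]
Thus for every $u<u_c$, in particular whenever $-\kappa>2uI_d$, there is Bose--Einstein condensation at every sufficiently small fixed $\nu$. For $u\notin\mathcal E$,
\[
\lim_{\nu\to0}\limsup_{L\to\infty}|n_0^{\nu,L}-m(u)^2|=0 .
\]
\item[(ii)] Let $d\geq2$, $u\neq u_\chi$, and let $\nu$ be sufficiently small. If $u>u_\chi$, then $\nu(\Gamma_1^{\nu,L})_{0,x}\leq Ce^{-c|x|}$ for all $L$ and $x\in\Lambda$. If $u<u_\chi$, then $\sum_x\liminf_L(\Gamma_1^{\nu,L})_{0,x}=\infty$.
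\end{itemize}
\end{theorem}

\begin{remark}
For $d=2$ and $\kappa\leq-2$ one has $0<u_\chi<\infty$. Finiteness is the usual high-temperature bound, and positivity follows from \cite{FS} and Wells' inequality, as observed by Dunlop; see \cite[Section 3]{DG}. Part (ii) then gives a Berezinskii--Kosterlitz--Thouless transition of the Bose gas, from exponential to nonsummable decay, located asymptotically at the classical transition point.
\end{remark}

\begin{remark}
Several questions remain open here. We do not prove that $\Gamma_p^{\nu,L}$ converges as $L\to\infty$ at fixed $\nu$, which \cite{FKSS} does for weak interactions; our bounds apply to every limit point. We prove condensation only for on-site interactions. We do not know whether $\mathcal E$, a set of discontinuities of the classical theory, is empty for $d\geq3$. Finally, for $u_c<u\leq u_\chi$ we show only that the condensate density tends to zero with $\nu$. For $d\geq3$ one expects $u_c=u_\chi$, but this is open even for the classical XY model \cite{DL}.
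\end{remark}

\subsection{Related results}
The closest earlier work is \cite{FKSS}. On a fixed finite graph, the convergence of the KMS condition is proved in \cite{AR}, and an expansion to all orders in $\nu$ in \cite{AFP}. For confined gases in the continuum see \cite{LNR,FKSS2,Lia}. The large-mass limit of \cite{FKSS}, which we do not consider, is extended to the continuum in \cite{GSS}.

Condensation of hard-core lattice bosons at half filling follows from reflection positivity \cite{DLS,ALSSY}, which is not available for $H$. A renormalization group approach to weakly interacting lattice bosons is developed in \cite{BFKT}. The recent preprint \cite{OAI} and its companions prove condensation for dilute continuum gases at sufficiently low temperature, by averaging over random paths. That argument is different from ours, and is not designed to locate the transition. We know of no earlier proof of condensation for the Bose--Hubbard model with nearest-neighbour hopping in the thermodynamic limit.

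We use several known tools. Theorem \ref{thm1} (i) is an instance of the $c$-number substitution \cite{LSY}. The use of Wells' inequality to remove a quenched dilution is due to Dario and Garban \cite{DG}. The induction in Lemma \ref{ratio} is Dobrushin's \cite{Do}, and the proof of exponential decay follows the Simon--Lieb argument in the random walk form of \cite{BFS}. Appendix \ref{app} adapts to the $|\phi|^4$ model known arguments for plane rotators and unbounded spins \cite{BFL,MMP,LP}.

\section{The Husimi measure of the Gibbs state}

In this section $\kappa\in\R$ is arbitrary and $v$ satisfies Assumption \ref{ass}.

\subsection{Notation}
A \emph{monomial} is a product of variables $\phi_x,\bar\phi_x$, or of operators $b_x,b_x^*$. Bounds on monomials may depend on their degree, but not on the sites involved. The normal-ordered operator corresponding to $M(\phi)$ is ${:}M{:}$. We write $\bar\partial_x=\partial/\partial\bar\phi_x$ and $(f,g)=\sum_x\bar f_xg_x$, and on the torus we abbreviate $v^L$ by $v$. The sectors of fixed particle number are finite-dimensional and $H$ grows quadratically in the particle number, so all traces below converge absolutely.

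A \emph{Gibbs measure} is a probability measure $\mu$ on $\C^{\Z^d}$ with $\sup_x\mu(\rho_x^k)<\infty$ for all $k$, whose conditional law in each finite set $B$, given the exterior, has density proportional to $e^{-S_B}$. Here $S_B$ collects the terms of the action on $\Z^d$ that involve $B$. The same definition applies on several copies of $\Z^d$, with no interaction between the copies.

Let $|\phi\rangle$ be the normalized coherent state with $b_x|\phi\rangle=\phi_x|\phi\rangle$. For an operator $A$ put $A(\phi)=(\pi\nu)^{-|\Lambda|}\langle\phi|A|\phi\rangle$. Then $\int A(\phi)\dd\phi=\tr A$, and
\begin{equation}\label{coh}
(Ab_x)(\phi)=\phi_xA(\phi),\qquad[b_x,A](\phi)=\nu\bar\partial_xA(\phi),\qquad A^*(\phi)=\overline{A(\phi)}.
\end{equation}
The \emph{Husimi measure} is $\mu^{\nu,L}=\varrho(\phi)\dd\phi$. Its moments are the anti-normal-ordered expectations.

\subsection{Moment bounds}
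\begin{lemma}\label{mom}
Every operator monomial $A$ satisfies $|\av A|\leq C$. Consequently $\av{{:}M{:}}=\mu^{\nu,L}(M)+O(\nu)$ for every monomial $M$.
\end{lemma}

\begin{proof}
In the occupation number basis a monomial $A$ of degree $n$ is a weighted shift. Since $|\varrho_{ab}|\leq(\varrho_{aa}+\varrho_{bb})/2$, translation invariance gives
\begin{equation}\label{shift}
|\av A|\leq C(1+\av{N_0^{n/2}}).
\end{equation}
In an eigenbasis of $H$, with energies $E_i$ and Gibbs weights $\varrho_i$, convexity of the exponential gives the energy--entropy inequality
\begin{equation}\label{eeb}
\av{A^*[H,A]}+\av{[A,A^*]}=\sum_{i,j}|A_{ji}|^2\big(\varrho_i(E_j-E_i)+\varrho_j-\varrho_i\big)\geq0 .
\end{equation}
For $A=b_x^k$, after division by $k\nu$, this reads
\[
\big\langle A^*A\,\big((v*N)_x-\tfrac12k\nu v(0)\big)\big\rangle\leq-\av{A^*b_x^{k-1}(hb)_x}+(k\nu)^{-1}\av{[A,A^*]}.
\]
The operator $A^*A=\prod_{j=0}^{k-1}(N_x-j\nu)$ vanishes unless $N_x\geq k\nu$, and then it is at least $k!\,k^{-k}N_x^k$. As $v\geq0$, the left-hand side is at least $c\av{N_x^{k+1}}-C$. By \eqref{shift} the right-hand side is at most $C(1+\av{N_x^k})$. H\"older's inequality yields $\av{N_x^{k+1}}\leq C$, and \eqref{shift} gives the first claim. The second follows because each commutator carries a factor $\nu$.
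\end{proof}

There is a classical counterpart. Let $\mu$ be a Gibbs measure, in infinite volume, on the torus, or in a box with a bounded boundary condition. Integration by parts gives
\begin{equation}\label{sd}
k\,\mu(\rho_x^{k-1})=\mu\big(\rho_x^{k-1}\bar\phi_x(h\phi)_x\big)+\mu\big(\rho_x^k(v*\rho)_x\big),\qquad k\geq1.
\end{equation}
Put $a_x=\mu(\rho_x^{k+1})^{1/(k+1)}$. If $a_y\leq2a_x$ for all neighbours $y\sim x$, then \eqref{sd} and H\"older's inequality give $v(0)a_x^2\leq k+Ca_x$. Hence, with $C$ independent of $k$,
\begin{equation}\label{max}
a_x\leq\max\Big\{C\sqrt k,\ \tfrac12\max_{y\sim x}a_y\Big\}.
\end{equation}
In particular the moments of $\mu^{\cl,L}$ are bounded uniformly in $L$.

\subsection{The relative Fisher information}
\begin{proposition}\label{fisher}
Let $s_x=\bar\partial_x\log\varrho(\phi)$ and $R_x=s_x+\bar\partial_xS$. Then $\|R_x\|_{L^2(\mu^{\nu,L})}\leq C\nu$.
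\end{proposition}

\begin{proof}
Write $\|\cdot\|$ for the norm of $L^2(\mu^{\nu,L})$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
|(X\varrho)(\phi)|^2\leq\varrho(\phi)\,(X\varrho X^*)(\phi).
\end{equation}
By \eqref{coh}, $\nu s_y+\phi_y=(b_y\varrho)(\phi)/\varrho(\phi)$. Thus \eqref{cs} and Lemma \ref{mom} give the rough bound
\begin{equation}\label{rough}
\|MR_y\|\leq C/\nu\qquad\text{for every monomial }M.
\end{equation}
Now define $A=\nu^{-1}[b_x,\varrho]+\varrho Y_x$, where
\begin{equation}\label{Y}
Y_x=\nu^{-1}[b_x,H]=(hb)_x+\tfrac\nu2v(0)b_x+\sum_yv(x-y)b_y^*b_yb_x .
\end{equation}
In the eigenbasis of $H$, Taylor's formula gives
\[
|A_{ji}|=\nu^{-1}|(b_x)_{ji}|\,\big|\varrho_i-\varrho_j+\varrho_j(E_i-E_j)\big|\leq\nu^{-1}|B_{ji}|(\varrho_i+\varrho_j),\qquad B=[H,[H,b_x]].
\]
The operator $B$ is a linear combination of monomials of degree at most $5$, and the absolute values of its coefficients sum to at most $C\nu^2$. Setting $X_{ji}=A_{ji}/(\varrho_i+\varrho_j)$ we have $A=X\varrho+\varrho X$. Applying \eqref{cs} to $X$ and $X^*$, we get
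\[
\|A(\phi)/\varrho(\phi)\|^2\leq2\av{X^*X+XX^*}\leq2\nu^{-2}\av{B^*B+BB^*}\leq C\nu^2 .
\]
On the other hand, \eqref{coh} gives $(\varrho b_y^*)(\phi)=(\bar\phi_y+\nu\bar s_y)\varrho(\phi)$, so that
\[
\frac{A(\phi)}{\varrho(\phi)}=R_x+\tfrac\nu2v(0)\phi_x+\nu\sum_yv(x-y)\phi_x\phi_y\bar s_y .
\]
The number $r=\|R_x\|$ is finite and independent of $x$. From $|\phi_x\phi_y|\leq\nu^{-1/2}+\nu|\phi_x\phi_y|^3$ and \eqref{rough} we obtain $\|\phi_x\phi_ys_y\|\leq C+\|\phi_x\phi_yR_y\|\leq C+\nu^{-1/2}r$. Therefore $r\leq C\nu+C\nu^{1/2}r$, which proves the claim if $\nu_0$ is small.
\end{proof}

\begin{corollary}\label{limit}
Consider a sequence along which $\nu\to0$, $L\to\infty$, and the mutual distances of $z_1,\dots,z_k$ in the torus diverge. Along a subsequence, the law of $(\phi_{z_1+\cdot},\dots,\phi_{z_k+\cdot})$ under $\mu^{\nu,L}$ converges, with all moments, to a Gibbs measure on $k$ copies of $\Z^d$. The same holds for $\mu^{\cl,L}$.
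\end{corollary}

\begin{proof}
The moment bounds give a subsequential limit $\mu$. Let $F$ be a smooth compactly supported function of finitely many variables. Then $\mu^{\nu,L}(\bar\partial_xF-F\bar\partial_xS)=-\mu^{\nu,L}(FR_x)=O(\nu)$, and for $\mu^{\cl,L}$ this expression vanishes. Since $v\in\ell^1$, we obtain $\mu(\bar\partial_xF-F\bar\partial_xS_B)=0$ for $x\in B$. Take $F$ to be a product of functions of the variables inside and outside $B$. It follows that, almost surely, the conditional law $\gamma$ in $B$ satisfies $\bar\partial_x(e^{S_B}\gamma)=0$ for all $x\in B$ as a distribution. Since $e^{S_B}\gamma$ is real, it is constant.
\end{proof}

\section{The mean-field limit for $\kappa>0$}

The two positivity conditions on $v$ make $S$ uniformly convex:
\[
\partial_t^2S(\phi+t\psi)\big|_{t=0}=2(\psi,h\psi)+4(\re\bar\phi\psi,v*\re\bar\phi\psi)+2(|\psi|^2,v*|\phi|^2)\geq2\kappa(\psi,\psi).
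\]
The logarithmic Sobolev inequality \cite{BE} and the transport inequality \cite{OV} for uniformly log-concave measures therefore give, for any probability measure $\mu$ on $\C^\Lambda$ with finite second moment and finite relative Fisher information,
\begin{equation}\label{W2}
W_2(\mu,\mu^{\cl,L})^2\leq\kappa^{-2}\sum_x\mu\Big(\Big|\bar\partial_x\log\frac{\dd\mu}{\dd\mu^{\cl,L}}\Big|^2\Big).
\end{equation}
Here $W_2^2$ is the minimum of $\E\sum_x|\phi_x-\phi_x'|^2$ over all couplings.

\begin{lemma}\label{laplace}
For $f:\Lambda\to[0,\infty)$ we have $\big|\av{e^{-(f,N)}}-\mu^{\cl,L}(e^{-(f,\rho)})\big|\leq C\nu(1+\|f\|_1)^2$.
\end{lemma}

\begin{proof}
Average an optimal coupling of $\mu^{\nu,L}$ and $\mu^{\cl,L}$ over translations. By \eqref{W2} and Proposition \ref{fisher}, the result satisfies $\E|\phi_x-\phi_x'|^2\leq C\nu^2$ for each $x$, hence $\E|\rho_x-\rho_x'|\leq C\nu$. So the two measures give expectations of $e^{-(f,\rho)}$ that differ by at most $C\nu\|f\|_1$. A Gaussian integral gives $\mu^{\nu,L}(e^{-(f,\rho)})=\av{\prod_x(1+\nu f_x)^{-1-N_x/\nu}}$. We conclude using Lemma \ref{mom} and $|(1+N_x/\nu)\log(1+\nu f_x)-f_xN_x|\leq\nu f_x+\nu f_x^2N_x$.
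\end{proof}

We recall the Symanzik and Ginibre representations \cite[Propositions 2.1 and 2.3, and the proof of Corollary 2.2]{FKSS}. Under $\E_\x$, let $\omega_1,\dots,\omega_p$ be independent random walks with generator $\Delta/2$ started at $\x$. For $\T\in(0,\infty)^p$ write $|\T|=\sum_iT_i$ and $\omega(\T)=(\omega_i(T_i))_i$. Then
\begin{align}
(\Gamma_p^{\cl,L})_{\x,\y}&=\sum_{\pi\in S_p}\int\dd\T\,e^{-\kappa|\T|}\,\E_\x\big[\mathbf 1_{\omega(\T)=\pi\y}\,\gamma^\cl_\T\big],\label{sym}\\
\nu^p(\Gamma_p^{\nu,L})_{\x,\y}&=\sum_{\pi\in S_p}\nu^p\sum_{\T\in(\nu\N^*)^p}e^{-\kappa|\T|}\,\E_\x\big[\mathbf 1_{\omega(\T)=\pi\y}\,\gamma^\nu_\T\big],\label{gin}
\end{align}
where $\N^*=\{1,2,\dots\}$ and
\[
\gamma^\cl_\T=\mu^{\cl,L}\big(e^{-(v*\tau,\,\rho+\tau/2)}\big),\qquad
\gamma^\nu_\T=\mathbf E\exp\Big(-\int_0^1(v*\tau^s,\,N(s)+\tau^s/2)\,\dd s\Big).
\]
Here $\tau_z=\sum_i\int_0^{T_i}\mathbf 1_{\omega_i(t)=z}\dd t$ is the local time, and $\tau_z^s=\nu\sum_i\sum_{0\leq j<T_i/\nu}\mathbf 1_{\omega_i(j\nu+s\nu)=z}$. The field $N(s)$ is defined like $\tau^s$ from the loops of the interacting Ginibre ensemble, whose expectation is $\mathbf E$.

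That ensemble is the Feynman--Kac expansion of $\Xi$. Hence $N(0)$ has the law of $(N_z)_z$ in the Gibbs state. Differentiating $\log\Xi$ in a hopping amplitude shows that the mean number of jumps from $x$ to $y\sim x$ is $\frac12\av{b_y^*b_x}\leq C$. Therefore
\begin{equation}\label{slow}
\mathbf E|N_z(s)-N_z(0)|\leq C\nu .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) The Berezin--Lieb inequalities (see \cite{LSY}) state that $\int e^{-S_-}\dd\phi\leq(\pi\nu)^{|\Lambda|}\Xi\leq\int e^{-S_+}\dd\phi$, where $S_-$ and $S_+$ are the normal and anti-normal symbols of $H$. Both satisfy $|S_\pm-S|\leq C\nu\sum_x(1+\rho_x)$. Up to factors $e^{O(\nu|\Lambda|)}$, the bounds are thus classical partition functions at $\kappa\pm C\nu$. By \eqref{sym}, $|\partial_\kappa\log\int e^{-S}\dd\phi|\leq|\Lambda|/\kappa$. The same applies to $v=0$, and (i) follows.

(ii) Let $\T\in(\nu\N^*)^p$, and let $J$ be the total number of jumps of the walks up to the times $\T$. Then $\E_\x J=d|\T|$, $\|\tau^s\|_1=\|\tau\|_1=|\T|$ and $\|\tau^s-\tau\|_1\leq2\nu J$. In $\gamma_\T^\nu$ we replace $N(s)$ by $N(0)$ using \eqref{slow}, then $\tau^s$ by $\tau$, and then apply Lemma \ref{laplace} with $f=v*\tau$. All exponents are nonpositive, so
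\[
\E_\x|\gamma_\T^\nu-\gamma_\T^\cl|\leq C\nu(1+|\T|)^2 .
\]
Next, write the sum in \eqref{gin} as an integral over $\T\in(0,\infty)^p$, with the integrand evaluated at $T_i'=\nu\lceil T_i/\nu\rceil$. The probability that $\omega(\T')\neq\omega(\T)$ is at most $dp\nu$. The local times differ by at most $p\nu$ in $\ell^1$, so $|\gamma^\cl_{\T'}-\gamma^\cl_\T|\leq C_p\nu(1+|\T|)$. Summing over $\y$ removes the indicator functions, and the left-hand side of (ii) is at most $C_p\nu\int e^{-\kappa|\T|}(1+|\T|)^2\dd\T$.

(iii) Let $\mu$ be a subsequential limit of $\mu^{\cl,L}$. It is a translation-invariant Gibbs measure by Corollary \ref{limit}. For any $L$, its marginal $\mu_\Lambda$ on $\C^\Lambda$ satisfies
\[
\bar\partial_x\log\frac{\dd\mu_\Lambda}{\dd\mu^{\cl,L}}=\mu\big(\bar\partial_xS-\bar\partial_xS_\Lambda\,\big|\,(\phi_y)_{y\in\Lambda}\big).
\]
If $r$ is the distance from $x$ to $\Z^d\setminus\Lambda$, the $L^2$ norm of this function is at most $C\mathbf 1_{r\leq1}+C\sum_{|z|\geq r}v(z)$. By \eqref{W2}, $W_2(\mu_\Lambda,\mu^{\cl,L})^2=o(|\Lambda|)$. Average a monomial $M$ over its translates contained in $\Lambda$, and use the moment bounds and the Cauchy--Schwarz inequality. This gives $\mu^{\cl,L}(M)\to\mu(M)$. Finally,
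\[
g^{\cl,L}=-\frac12\int_0^1\dd t\sum_yv^L(y)\,\mu^{\cl,L}_{tv}(\rho_0\rho_y),
\]
where the subscript denotes the interaction. The expectation is at most $2\kappa^{-2}$ by \eqref{sym}, so dominated convergence applies.
\end{proof}

\begin{remark}\label{opt}
By \eqref{sd}, the expression $(h\Gamma_1)_{x,x}+\sum_yv(x-y)(\Gamma_2)_{(x,y),(x,y)}$ equals $1$ for $\Gamma_p=\Gamma_p^{\cl,L}$. By \eqref{eeb} we have $\av{b_x^*Y_x}\leq1$, so by \eqref{Y} the same expression is at most $1-\frac\nu2v(0)\av{N_x}$ for $\Gamma_p=\nu^p\Gamma_p^{\nu,L}$. Hence the errors for $p=1$ and $p=2$ cannot both be $o(\nu)$, even at fixed $L$.
\end{remark}

\section{Comparison of the Bose gas with the classical field theory}

From now on $\kappa\in\R$ and $v=u\delta_0$. We put
\[
\alpha=d+\kappa,\qquad U(\rho)=U_u(\rho)=\alpha\rho+\tfrac u2\rho^2,\qquad\lambda_u(\dd\phi)=\pi^{-1}e^{-U_u(|\phi|^2)}\dd\phi .
\]

\subsection{Correlation inequalities}
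On a finite set of sites, consider probability measures
\begin{equation}\label{ferro}
\mu(\dd\phi)\propto\exp\Big(\sum_{\{x,y\}}J_{xy}\re\bar\phi_x\phi_y+\sum_x\re\bar\eta_x\phi_x\Big)\prod_x\lambda_x(\dd\phi_x),
\end{equation}
where the $\lambda_x$ are rotation invariant and $\int e^{a\rho}\dd\lambda_x<\infty$ for all $a$. The measure $\mu^{\cl,L}$ has $J_{xy}=\mathbf 1_{x\sim y}$, $\eta=0$ and $\lambda_x=\lambda_u$. We write $\lambda\succeq\lambda'$ if
\begin{equation}\label{wells}
\iint(|\phi|+|\phi'|)^j(|\phi|-|\phi'|)^k\,\lambda(\dd\phi)\lambda'(\dd\phi')\geq0\qquad\text{for all integers }j,k\geq0 .
\end{equation}
This holds if $\lambda'=\delta_0$. By symmetrization, it also holds if $\dd\lambda'/\dd\lambda$ is nonincreasing in $|\phi|$. The following lemma combines the inequalities of \cite{Gi,MMP,We}; we recall its proof in Appendix \ref{app}.

\begin{lemma}\label{G}
Let $\mu,\mu'$ be as in \eqref{ferro}, with $J\geq J'\geq0$, $\eta\geq|\eta'|$ and $\lambda_x\succeq\lambda_x'$. Then every product of functions $\re(M(\phi)+\zeta M(\phi'))$, with monomials $M$ and numbers $|\zeta|\leq1$, has nonnegative expectation under $\mu\otimes\mu'$. In particular, for monomials $M,M'$,
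\begin{equation}\label{G12}
|\mu'(M)|\leq\mu(M),\qquad\mu(MM')+\mu(\bar MM')\geq2\mu(M)\mu(M').
\end{equation}
\end{lemma}

\subsection{The jump representation}
A \emph{jump configuration} $\xi$ assigns to each directed edge $e$ of $\Lambda$ a finite set of times $\xi_e\subset(0,1)$, of cardinality $k_e$. Let $\dd\xi$ be the product over $e$ of the measures $\sum_k\frac{2^{-k}}{k!}\dd t_1\cdots\dd t_k$. If $w_x$ is a function of the jumps entering or leaving $x$, we put
\[
Z(w)=\int\dd\xi\prod_xw_x(\xi).
\]

Let $M$ be a monomial. Expand $\tr(e^{-H}{:}M{:})$ in a Dyson series in the hopping term $\frac12\sum_{(x,y)}b_y^*b_x$. All terms are nonnegative, and the trace factorizes over the sites. At the site $x$ the occupation number makes an up-step at each entering jump and a down-step at each leaving jump. At time $0$ it also makes a down-step for each factor $\phi_x$ of $M$, followed by an up-step for each factor $\bar\phi_x$.

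The weight vanishes unless the numbers of up-steps and down-steps agree. \emph{We denote this common number by $m$, and all weights below are zero if the two numbers differ.} Write the occupation number as $n+\sigma(t)$, where $n\geq0$ is the lowest level visited. Let $\sigma_i\in[1,m]$ be the value of $\sigma$ after the $i$-th up-step. A step between the levels $j-1$ and $j$ contributes $\sqrt{\nu j}$, and such steps are made equally often in both directions. Hence $\nu^{|\Lambda|}\tr(e^{-H}{:}M{:})=Z(w^{\nu,M})$, where
\begin{equation}\label{wnu}
w_x^{\nu,M}=\nu\sum_{n\geq0}\exp\Big(-\int_0^1U(\nu n+\nu\sigma(t))\,\dd t\Big)\prod_{i=1}^m\nu(n+\sigma_i).
\end{equation}
Likewise, expanding $\exp(\frac12\sum_{(x,y)}\bar\phi_y\phi_x)$ shows that a classical single-site measure $\lambda$ corresponds to the weight
\[
w^\lambda=\int\phi^{\#\text{down-steps}}\,\bar\phi^{\,\#\text{up-steps}}\,\dd\lambda=\int\rho^m\dd\lambda .
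\]
When $M=1$ we omit the superscript $M$, and use the norm $\|w\|=\sup_\xi|w(\xi)|(2d)^m/m!$. A real weight is \emph{symmetric} if it is unchanged when all jumps are reversed and $t$ is replaced by $1-t$. Both $w^\nu$ and $w^\lambda$ are symmetric.

We need two lemmas. The first bounds the quantum weight from below by a classical one, up to edge factors that will integrate out exactly. Let $\E_k$ denote the average over $k$ independent uniform points of $(0,1)$.

\begin{lemma}\label{site}
There are $u_1\in[u,u+C\nu]$ and a positive function $g$ of finite subsets of $(0,1)$, invariant under $t\mapsto1-t$ and with $\E_kg^2=1$ for all $k$, such that the weights $\tilde w_x^M=\big(\int\rho^m\dd\lambda_{u_1}\big)\prod_{e\ni x}g(\xi_e)$ have the following properties.
\begin{itemize}
\item[(i)] $w_x^{\nu,M}\geq e^{-C\nu(1+l)^2}\tilde w_x^M$, where $l$ is the degree of $M$ in $\phi_x,\bar\phi_x$.
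\item[(ii)] $\|w^\nu-w^{\lambda_u}\|+\|\tilde w-w^{\lambda_u}\|\leq C\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Q_e=\sup_t\big||\xi_e\cap(0,t]|-k_et\big|\leq k_e$. The Dvoretzky--Kiefer--Wolfowitz inequality \cite{DKW}, $\mathbb P_k(Q>r)\leq Ce^{-2r^2/k}$, gives $\E_kQ^2\leq Ck$. The numbers of jumps entering and leaving $x$ differ by at most $l$, so $\max\sigma\leq2l+2\sum_{e\ni x}Q_e$. For $\rho\in[\nu n,\nu n+\nu]$ we have
\[
\nu(n+\sigma_i)\geq\rho,\qquad U(\nu n+\nu\sigma(t))\leq U(\rho)+C\nu(1+\rho^2+\max\sigma^2).
\]
Inserting this in \eqref{wnu} gives, for some constant $C_0$,
\[
w_x^{\nu,M}\geq e^{-C\nu(1+l)^2}\prod_{e\ni x}e^{-C_0\nu Q_e^2}\int_0^\infty\rho^me^{-U(\rho)-C\nu\rho^2}\dd\rho .
\]
Define $g=e^{-C_0\nu Q^2}(\E_ke^{-2C_0\nu Q^2})^{-1/2}$ on sets of cardinality $k$. By Jensen's inequality, $e^{-C_0\nu Q^2}\geq e^{-C_1\nu k}g$. Since $\sum_{e\ni x}k_e\leq2m$, we may replace the product over $e$ by $e^{-2C_1\nu m}\prod_eg(\xi_e)$. The substitution $\rho\mapsto e^{2C_1\nu}\rho$ removes the factor $e^{-2C_1\nu m}$ and changes the exponent by at most $C\nu(1+\rho^2)$. This proves (i) with $u_1=u+C\nu$.

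For (ii), note that $1-C\nu m^2\leq\prod_{e\ni x}g(\xi_e)\leq e^{C\nu m}$ and $0\leq\lambda_u-\lambda_{u_1}\leq C\nu\rho^2\lambda_u$. Moreover $\int(1+\rho^2)\rho^m\dd\lambda_u\leq C_\varepsilon m!\,\varepsilon^m$ for every $\varepsilon>0$, because
\begin{equation}\label{elem}
r^m\leq m!\,\varepsilon^me^{r/\varepsilon}\qquad(r\geq0).
\end{equation}
This bounds $\|\tilde w-w^{\lambda_u}\|$. With (i), it also gives the required lower bound on $w^\nu-w^{\lambda_u}$. For the upper bound, the convexity of $U$ gives $w^\nu\leq W_\nu(m)$, where
\[
W_\varepsilon(m)=\int_0^\infty(\rho+\varepsilon m)^me^{-U(\rho)+C\varepsilon(1+m+\rho)}\dd\rho .
\]
By \eqref{elem}, $\|W_\varepsilon\|<\infty$ for some fixed small $\varepsilon$. Since $W_\varepsilon$ is convex in $\varepsilon$, we have $W_\nu-W_0\leq(\nu/\varepsilon)W_\varepsilon$, and $W_0=w^{\lambda_u}$.
\end{proof}

The second lemma holds in every phase, because its expansion is performed at a fixed classical field.

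\begin{lemma}\label{ratio}
There is $\delta>0$, independent of $L$, with the following property. If all $w_x$ are symmetric and $\|w_x-w^{\lambda_u}\|\leq\delta$, then $Z(w)>0$. Replacing one $w_x$ by another such weight multiplies $Z(w)$ by at most $3$.
\end{lemma}

\begin{proof}
For $K\geq1$ let $\lambda$ be the restriction of $\lambda_u$ to $|\phi|\leq K$, and write $w_x=w^\lambda+r_x$. By \eqref{elem}, $\|r_x\|\leq\delta'=\delta+Ce^{-uK^4/4}$. Expand $\prod_x(w^\lambda+r_x)$, and let $R$ be the set of sites at which $r_x$ is chosen. At each $y\notin R$, write $w^\lambda$ as an integral over $\phi_y$.

We now integrate over the jumps. Each edge $\{x,y\}$ disjoint from $R$ gives $e^{\re\bar\phi_x\phi_y}$. The edges meeting a connected component $X$ of $R$ give a function $Z_X(\phi)$ of the fields adjacent to $X$. Reversing the jumps conjugates these fields, so $Z_X$ is real by symmetry. To bound it, replace the fields by $K$ and $r_x$ by $\delta'm!(2d)^{-m}$. The numbers $m!(2d)^{-m}$ are the moments of the Gaussian measure $\frac{2d}\pi e^{-2d|\psi|^2}\dd\psi$. Resumming, and using $\sum_{\{x,y\}}\re\bar\psi_x\psi_y\leq d\sum_x|\psi_x|^2$, we find
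\[
|Z_X(\phi)|\leq\Big(\delta'\,\frac{2d}\pi\int e^{-d|\psi|^2+2dK|\psi|}\dd\psi\Big)^{|X|}.
\]
This also shows that the expansion converges absolutely. Introduce dummy variables $\phi_x$ for $x\in R$, and put
\[
z_X(\phi)=\lambda(\C)^{-|X|}Z_X(\phi)\prod_{x\sim y,\ \{x,y\}\cap X\neq\emptyset}e^{-\re\bar\phi_x\phi_y},\qquad
\Theta_V(\phi)=\sum_{R\subset V}\ \prod_{X\text{ component of }R}z_X(\phi),
\]
where each edge is counted once. Then
\[
Z(w)=\int\Theta_\Lambda(\phi)\prod_{\{x,y\}:\,x\sim y}e^{\re\bar\phi_x\phi_y}\prod_x\lambda(\dd\phi_x),\qquad|z_X|\leq(C\delta'e^{CK^2})^{|X|}.
\]
There are at most $(2d)^{2n}$ connected sets of size $n$ containing a given site. We can therefore choose $K$ large, and then $\delta$ small, so that $\sum_{X\ni x}2^{(2d+1)|X|}|z_X|\leq\frac12$.

We claim that $\Theta_V>0$ and $|\Theta_V/\Theta_{V\setminus x}-1|\leq\frac12$ for $x\in V$. Let $\bar X$ consist of $X$ and its neighbours. Then
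\[
\Theta_V=\Theta_{V\setminus x}+\sum_{x\in X\subset V}z_X\Theta_{V\setminus\bar X}.
\]
By induction on $|V|$ we have $0<\Theta_{V\setminus\bar X}\leq2^{(2d+1)|X|}\Theta_{V\setminus x}$, which gives the claim. Since $\Theta_{\Lambda\setminus x}$ does not depend on $w_x$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $M=\prod_i\bar\phi_{y_i}\phi_{x_i}$. For $D\subset\Lambda$, let $\mu_D$ be the measure \eqref{ferro} on the torus with $J_{xy}=\mathbf 1_{x\sim y}$, $\eta=0$, and single-site measures $\delta_0$ on $D$ and $\lambda_{u_1}$ elsewhere.

\paragraph{Step 1: the defect set.}
Let $q=A\nu$, with $A$ a large constant, and write
\[
w^\nu=(1-q)\tilde w+q\hat w,\qquad\hat w=\tilde w+(w^\nu-\tilde w)/q .
\]
By Lemma \ref{site}, $\hat w\geq0$ and $\|\hat w-w^{\lambda_u}\|\leq C\nu+C/A$. We fix $A$, and then $\nu_0$, so that $q\leq\frac12$ and both $\tilde w$ and $\hat w$ satisfy the hypothesis of Lemma \ref{ratio}. Let $Z_D$ be the integral with the weight $q\hat w$ on $D$ and $(1-q)\tilde w$ elsewhere. Then $P(D)=Z_D/Z(w^\nu)$ is a probability measure on the subsets of $\Lambda$. By Lemma \ref{ratio},
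\begin{equation}\label{sparse}
P(D\cup\{x\})\leq6qP(D)\qquad(x\notin D).
\end{equation}

\paragraph{Step 2: defects act as sources.}
In $Z(w^{\nu,M})$ we apply Lemma \ref{site} (i) at the sites of $M$ and the above decomposition at all other sites. This gives $Z(w^{\nu,M})\geq e^{-C_p\nu}\sum_DZ_D(M)$. The sum is over the sets $D$ containing no site of $M$, and $Z_D(M)$ is defined like $Z_D$ with $\tilde w^M$ in place of $\tilde w$.

Fix the jumps on the edges meeting $D$. On any other edge $e$, the integrand depends on the jump times only through the factor $g(\xi_e)^2$, whose average is $1$. Summing over the $k_e$ on these edges thus reproduces the classical measure $\mu_D$. The fixed jumps between $D$ and its complement contribute a monomial $M'$. Hence
\[
Z_D(M)=\sum_{M'}c_D(M')\,\mu_D(MM'),\qquad Z_D=\sum_{M'}c_D(M')\,\mu_D(M'),
\]
with coefficients $c_D(M')\geq0$ that do not depend on $M$. By the second inequality of \eqref{G12},
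\[
Z_D(M)+Z_D(\bar M)\geq2Z_D\,\mu_D(M).
\]
The expectations $\av{{:}M{:}}$ and $\av{{:}\bar M{:}}$ are real and conjugate, hence equal. Also $\mu_D(M)=0$ if $D$ contains a site of $M$. We conclude that
\begin{equation}\label{quenched}
\av{{:}M{:}}\geq e^{-C_p\nu}\sum_{D\subset\Lambda}P(D)\,\mu_D(M).
\end{equation}

\paragraph{Step 3: annealed dilution.}
Let $\mu^*$ be the classical measure on the torus with single-site measure $\lambda^*=\lambda_{u_1}+\zeta\delta_0$. Let $P^*$ be the law of its zero set, so that $\mu^*=\sum_DP^*(D)\mu_D$. For $x\notin D$,
\[
\frac{P^*(D\cup\{x\})}{P^*(D)}=\frac{\zeta}{\lambda_{u_1}(\C)}\,\mu_D\Big(e^{-\sum_{y\sim x}\re\bar\phi_x\phi_y}\Big)\geq c\zeta .
\]
Here we used Jensen's inequality and $\mu_D(\bar\phi_x\phi_y)\leq\mu^{\cl,L}(\bar\phi_x\phi_y)\leq C$. Choose $\zeta=6q/c$. Given the state of any set of other sites, the probability that $x\in D$ is then at least $6q/(1+6q)$ under $P^*$. By \eqref{sparse} it is at most this number under $P$. Revealing the sites one at a time, we couple the two sets so that $D\subset D^*$. By \eqref{G12}, $\mu_D(M)$ is decreasing in $D$. So the sum in \eqref{quenched} is at least $\mu^*(M)$.

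\paragraph{Step 4: removing the dilution.}
By \eqref{G12} it remains to show that $\lambda^*\succeq\lambda_{u_1+\varepsilon}$ for $\varepsilon=C\zeta^{2/3}$. We may assume $\varepsilon\leq1$. The radial density of $\lambda_{u_1+\varepsilon}$ is $f(r)=2re^{-U_{u_1+\varepsilon}(r^2)}$. That of $\lambda_{u_1}$ is $\chi f$, where $\chi(r)=e^{\varepsilon r^4/2}$. Condition \eqref{wells} is trivial for even $k$. For odd $k$ its left-hand side equals
\[
\iint_{r>r'}(r+r')^j(r-r')^k\big(\chi(r)-\chi(r')\big)f(r)f(r')\,\dd r\,\dd r'-\zeta\int_0^\infty t^{j+k}f(t)\,\dd t .
\]
We bound $r+r'$ from below by $t=r-r'$. It then suffices to prove that, for all $t>0$,
\[
I(t)=\int_0^\infty\big(\chi(t+r)-\chi(r)\big)\frac{f(t+r)}{f(t)}f(r)\,\dd r\geq\zeta .
\]
For $t\leq1$ restrict to $r\in[1,2]$. There $\chi(t+r)-\chi(r)\geq2\varepsilon t$, while $f(t)\leq Ct$, so $I(t)\geq c\varepsilon$. For $t\geq1$ restrict to $r\leq t^{-3}$. There $f(t+r)\geq cf(t)$ and $\chi(t+r)-\chi(r)\geq\chi(t)-1\geq(\varepsilon t^4/2)^{3/2}$, while $\int_0^{t^{-3}}f\geq ct^{-6}$. In both cases $I(t)\geq c\varepsilon^{3/2}$. Since $\zeta=O(\nu)$, the theorem is proved.\qed

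\section{The infinite-volume limit for an on-site interaction}

We call $u$ \emph{regular} if $u'\mapsto\mu_{u'}^+(M)$ is right-continuous at $u$ for every monomial $M$, and we let $\mathcal E$ be the set of all other couplings. A monomial is \emph{neutral} if it has as many factors $\phi$ as $\bar\phi$. Its translate by $z$ is denoted by $M^{(z)}$. The following facts about the classical theory are proved in Appendix \ref{app}.

\begin{proposition}\label{class}
Let $d\geq2$.
\begin{itemize}
\item[(i)] The limit $\mu_u^+$ exists and is a translation-invariant Gibbs measure. Its moments are nonnegative and nonincreasing in $u$. Every Gibbs measure $\mu$ on $k$ copies of $\Z^d$, with fields $\phi^1,\dots,\phi^k$, satisfies
\begin{equation}\label{dom}
\Big|\mu\Big(\prod_jM_j(\phi^j)\Big)\Big|\leq\prod_j\mu_u^+(M_j).
\end{equation}
Moreover $\mu_u^+(\prod_jM_j^{(z_j)})\to\prod_j\mu_u^+(M_j)$ as the mutual distances of the $z_j$ diverge.
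\item[(ii)] The set $\mathcal E$ is at most countable and contained in $\{u:m(u)>0\}$. If $d=2$ then $m\equiv0$. For regular $u$ and neutral $M$ we have $\mu^{\cl,L}(M)\to\mu_u^+(M)$.
\item[(iii)] Let $d\geq3$. For regular $u$, $|\Lambda|^{-2}\sum_{x,y}(\Gamma_1^{\cl,L})_{x,y}\to m(u)^2$ along even $L$. For all $u$, $m(u)^2\geq-\kappa/(2u)-I_d$.
\end{itemize}
\end{proposition}

\subsection{Convergence and condensation}
\begin{proof}[Proof of Theorem \ref{thm3}]
By Proposition \ref{class} (ii), only the displayed limit remains to be shown. Suppose that it fails for a regular $u$. Then there are $\delta>0$, $\nu_n\to0$ and neutral monomials $M_n$ of degree $2p$ such that, for each $n$,
\begin{equation}\label{contra}
|\av{{:}M_n{:}}-\mu_u^+(M_n)|\geq\delta\qquad\text{for $\nu=\nu_n$ and infinitely many }L.
\end{equation}
Along a subsequence, $M_n=\prod_{j=1}^kA_j^{(z_{j,n})}$ with fixed monomials $A_j$ and points $z_{j,n}$ whose mutual distances diverge. Put $a(u')=\prod_j\mu_{u'}^+(A_j)$, so that $\mu_{u'}^+(M_n)\to a(u')$ for every $u'$. Choose a regular $u'>u$ with $a(u')>a(u)-\delta/2$. Then choose $L_n\to\infty$ satisfying \eqref{contra}, so large that the distances also diverge in the torus and that, at the coupling $u'$, $\mu^{\cl,L_n}(M_n)\to a(u')$.

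Lemma \ref{mom}, Corollary \ref{limit} and \eqref{dom} give $\limsup_n\av{{:}M_n{:}}\leq a(u)$. Theorem \ref{thm2} and \eqref{G12} give $\liminf_n\av{{:}M_n{:}}\geq a(u')$. This contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4} (i)]
For the lower bound, sum Theorem \ref{thm2} over $x,y$ and apply Proposition \ref{class} (iii) at a regular coupling in $[u+C\nu^{2/3},u+2C\nu^{2/3}]$. If $u$ is regular, this lower bound tends to $m(u)^2$. Since $\Gamma_1^{\nu,L}$ is a positive translation-invariant operator, we also have $n_0^{\nu,L}\leq\nu|B_\ell|^{-2}\sum_{x,y\in B_\ell}(\Gamma_1^{\nu,L})_{x,y}$. Let $L\to\infty$, then $\nu\to0$, then $\ell\to\infty$. By Theorem \ref{thm3} and Proposition \ref{class} (i), the right-hand side tends to $m(u)^2$. (This upper bound holds also for $d=2$, where $m=0$.)
\end{proof}

\subsection{Exponential decay}
Let $B\subset\Lambda$, and let $V:B\times[0,1]\to[0,\infty)$ be bounded and measurable. Consider the jump representation on $B$, with $U(\rho)$ replaced by $U(\rho)+V_y(t)\rho$ at the site $y$. Let $G_B^V(x,s;z,t)$ be the ratio of the integral with an extra up-step at $(x,s)$ and an extra down-step at $(z,t)$ to the integral without them. If $s=t$ the down-step comes first.

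\begin{lemma}\label{box}
For a fixed box $B$ we have $\limsup_{\nu\to0}\sup_{V,s,t}G_B^V(x,s;z,t)\leq\mu_u^+(\bar\phi_x\phi_z)$.
\end{lemma}

\begin{proof}
Take any sequence of $(\nu,V,s,t)$ with $\nu\to0$. We may assume that $\bar V_y=\int_0^1V_y$ converges to some $a_y\in[0,\infty]$ for each $y$. Dividing the weights at $y$ by $\nu\sum_ne^{-U(\nu n)-\nu n\bar V_y}$ does not change $G_B^V$. Each weight then becomes an average over $n$, with probabilities proportional to $e^{-U(\nu n)-\nu n\bar V_y}$, of a quantity bounded by $e^{|\alpha|\nu m}(\nu n+\nu m)^m$.

This bound increases in $n$, so its average decreases in $\bar V_y$. At $\bar V_y=0$ the average is at most $Cm!(2d)^{-m}$ by \eqref{elem}. For fixed $m$ the weight converges, uniformly in the times of the steps, to the $m$-th moment of $\rho$ under the normalization of $e^{-a_y\rho}\lambda_u$. If $a_y=\infty$ this measure is $\delta_0$, by the monotonicity just noted. The majorant is integrable, as in Lemma \ref{ratio}. Hence $G_B^V$ converges to the classical two-point function in $B$ with these single-site measures, and \eqref{G12} gives the claim.
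\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4} (ii)]
For $u<u_\chi$, apply Theorem \ref{thm2} and Proposition \ref{class} (ii) at a regular coupling in $(u,u_\chi)$.

Let $u>u_\chi$, and put $F(x,s)=G_\Lambda^0(x,s;0,0)=\tr(\varrho^{1-s}b_x^*\varrho^sb_0)$. Since $\varrho_i^{1-s}\varrho_j^s\leq\varrho_i+\varrho_j$, Lemma \ref{mom} gives $F\leq C$.

We rewrite $G_B^V$ in terms of particle paths, as in the derivation of the Ginibre representation \cite[Appendix A.2]{FKSS}. This is a rearrangement of nonnegative terms, so it is valid for all $\kappa$. The numerator becomes $\nu$ times an integral over an open path in $B$ from $(x,s)$ to $(z,t)$ and over a collection of loops in $B$; the denominator contains only the loops. Paths may wind any number of times around the time circle $\R/\Z$, and each jump has the weight $\frac\nu2\dd t$. The loops are integrated against $\sum_n\mathbb L^{\otimes n}/n!$, where $\mathbb L$ is a single-loop measure. The integrand is $\exp(-\sum_y\int_0^1(U(N_y)+V_yN_y)\dd t)$, where $N_y(t)/\nu$ is the number of particles at $y$ at time $t$.

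Let $B=x+B_\ell$, with $0\notin B$ and $L>2\ell+2$. In $F(x,s)$, cut the open path at its first jump out of $B$, from $z$ to $z'$ at time $t$. Fix the remainder of the path and all loops not contained in $B$, and let $N'$ be their occupation field. Since $U(N+N')=U(N)+U(N')+uN'N$, the first part of the path and the loops in $B$ feel the potential $V=uN'\geq0$. Their integral, multiplied by $\nu$, is $G_B^V(x,s;z,t)$ times the integral over the loops in $B$ alone. Bounding $G_B^V$ by its supremum and resumming, we obtain
\[
F(x,s)\leq\frac12\sum_{z\in B,\ z'\notin B,\ z'\sim z}\ \sup_{V,t}G_B^V(x,s;z,t)\ \sup_tF(z',t).
\]
Since $\sum_z\mu_u^+(\bar\phi_0\phi_z)<\infty$, Lemma \ref{box} allows us to fix $\ell$ so that the coefficients sum to at most $\frac12$ for all small $\nu$. Iteration gives $F(x,0)\leq C2^{-|x|_\infty/(\ell+1)}$. For $L\leq2\ell+2$ the claim follows from $F\leq C$.
\end{proof}

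\appendix
\section{The classical field theory}\label{app}

\subsection{Proof of Lemma \ref{G}}
The exponent of $\mu\otimes\mu'$ is a positive combination of functions of the stated form. After expanding the exponential we may therefore assume that all couplings and fields vanish. By convexity we may take $\zeta=e^{2i\vartheta}$. Write the phases of $\phi$ and $\phi'$ as $\beta-\beta'$ and $\beta+\beta'$, with $\beta,\beta'$ independent and uniform. If $M=Re^{ia\cdot\arg\phi}$ with $R=|M|$, then
\[
\re(M(\phi)+\zeta M(\phi'))=(R+R')\cos(a\cdot\beta+\vartheta)\cos(a\cdot\beta'+\vartheta)+(R-R')\sin(a\cdot\beta+\vartheta)\sin(a\cdot\beta'+\vartheta).
\]
In any product of such expressions the angular integrals are squares. The functions $R\pm R'$ are polynomials with nonnegative coefficients in the variables $|\phi_x|\pm|\phi_x'|$, so the radial integrals are nonnegative by \eqref{wells}. Since $\mu(M)$ is real, a single factor gives the first inequality of \eqref{G12}. Two factors with $\zeta=-1$ and $\mu'=\mu$ give the second.\qed

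\subsection{Proof of Proposition \ref{class} (i)}
Let $\mu_\ell^0$ and $\mu_\ell^+$ be the Gibbs measures in $B_\ell$ with boundary conditions $0$ and $\ell$. By \eqref{max}, both satisfy $a_x\leq\max\{C\sqrt k,\ell^22^{-\operatorname{dist}(x,B_\ell^c)}\}$. Hence, for each $x$, the expectations of $e^{c\rho_x^2}$ are bounded as $\ell\to\infty$, with $c$ and the limiting bound independent of $x$. Subsequential limits are thus Gibbs measures determined by their moments. By \eqref{G12} the moments with boundary condition $0$ increase with the domain. So $\mu^0=\lim_\ell\mu_\ell^0$ exists and is translation invariant.

Let $\mu$ be a Gibbs measure on $k$ copies. With probability tending to $1$, all fields adjacent to the copies of $B_\ell$ have modulus at most $\ell$. Condition on the exterior of these boxes, and use \eqref{G12} on this event and the Cauchy--Schwarz inequality on its complement. This gives $|\mu(\prod_jM_j(\phi^j))|\leq\liminf_\ell\prod_j\mu_\ell^+(M_j)$. Applied to the limit points of $\mu_\ell^+$ and their translates, this shows that $\mu^+$ exists and is translation invariant. It also proves \eqref{dom}. Positivity and monotonicity in $u$ follow from \eqref{G12}.

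Iterating the second inequality of \eqref{G12} gives $\mu^+(\prod_j\re M_j^{(z_j)})\geq\prod_j\mu^+(M_j)$. The left-hand side is an average of $2^k$ moments, in which each $M_j$ is or is not conjugated. As the distances diverge, the limit points of the joint law of the $k$ translated fields are Gibbs measures on $k$ copies. By \eqref{dom}, each of the $2^k$ moments has upper limit at most $\prod_j\mu^+(M_j)$. So each converges to this product.\qed

\subsection{Proof of Proposition \ref{class} (ii)}
We begin with two lemmas.

\begin{lemma}\label{uniq}
Let $d\geq2$. If $\mu^+(\rho_0^j)=\mu^0(\rho_0^j)$ for $j=1$ or for $j=2$, then $\mu^+(M)=\mu^0(M)$ for all neutral $M$.
\end{lemma}

\begin{proof}
Let $X,X_1,\dots,X_n$ be among the functions $\rho_x$, $\rho_x^2$ and $\re\bar\phi_x\phi_y$ with $x\sim y$. The function
\[
\Phi(t)=\iint\big(X(\phi)-X(\phi')\big)\,e^{\sum_it_i(X_i(\phi)+X_i(\phi'))}\,\mu^+(\dd\phi)\mu^0(\dd\phi')
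\]
is analytic near $0$. For small real $t$ of either sign, the exponential changes $J$ and $\lambda_x$ in the same way in both measures and keeps $J\geq0$. Lemma \ref{G}, applied in finite volume, gives $\Phi\geq0$ and $\partial_i\Phi\geq0$. If $\mu^+(X)=\mu^0(X)$, then $\Phi$ vanishes when all $t_i\leq0$, and hence identically. Taking $X=X_1,\dots,X_n$ in turn, we see that if each $X_i$ has the same mean under $\mu^+$ and $\mu^0$, then the two logarithmic Laplace transforms of $(X_1,\dots,X_n)$ have the same gradient. The two joint laws then agree.

In particular $\rho_0$ has the same law under both measures. By \eqref{sd} with $k=1$, the sum $\sum_{y\sim x}\re\bar\phi_x\phi_y$ has the same mean, and by \eqref{G12} so has each of its terms. Hence the joint laws of all $\rho_x$ and $\re\bar\phi_x\phi_y$ agree.

These variables determine the phase difference along each edge up to a sign. For Lebesgue-almost every $\phi$, the condition that the differences sum to zero modulo $2\pi$ around a plaquette fixes the four signs up to a common one. Since $d\geq2$, the variables determine $\phi$ in any box up to a global rotation and conjugation, outside a null set. They therefore determine $\re M$ for neutral $M$. Both measures have absolutely continuous marginals and real moments, so the lemma follows.
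\end{proof}

\begin{lemma}\label{rw}
Let $\mu$ be as in \eqref{ferro} on a box or a torus, with $J_{xy}=\mathbf 1_{x\sim y}$, $\lambda_x=\lambda_u$ and $\eta\geq0$. Let $G(x,z)$ be the expectation of $\phi_x\bar\phi_z$ at $\eta=0$. Then
\[
\mu(\phi_xM)\leq\mu(\phi_x)\mu(M)+\sum_zG(x,z)\,\mu(\bar\partial_zM).
\]
\end{lemma}

\begin{proof}
We use the random walk expansion of \cite{BFS}. For $t=(t_z)$ with $t_z\geq0$, put $[M]_t=\mu(M\prod_ze^{-U(t_z)-ut_z\rho_z})$. Since $\phi\,e^{-U(\rho+t)}=-\bar\partial\int_0^\infty e^{-U(\rho+t+s)}\dd s$, integration by parts gives
\[
[\phi_xM]_t=\int_0^\infty\Big[\bar\partial_xM+\tfrac12\eta_xM+\tfrac12\sum_{y\sim x}\phi_yM\Big]_{t+s\delta_x}\dd s .
\]
We iterate this identity. With volume-dependent constants, the remainder after $n$ steps is at most $Cd^n\int_0^\infty\frac{T^{n-1}}{(n-1)!}e^{|\alpha|T-cT^2}\dd T$, which tends to zero. Hence
\[
\mu(\phi_xM)=\sum_z\int\pi_{xz}(\dd t)\,[\bar\partial_zM+\tfrac12\eta_zM]_t,
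\]
with positive measures $\pi_{xz}$ that depend only on the graph. By \eqref{G12}, $[M']_t\leq\mu(M')[1]_t$ for every monomial $M'$. The terms containing $\eta$ thus sum to at most $\mu(M)\mu(\phi_x)$, by the case $M=1$. Since $\partial_{t_z}\log[1]_t=-U'(t_z)-u[\rho_z]_t/[1]_t$, \eqref{G12} also shows that $[1]_t$ increases when $\eta$ is set to zero. Hence $\int\pi_{xz}(\dd t)[1]_t\leq G(x,z)$, by the case $M=\bar\phi_z$, $\eta=0$.
\end{proof}

We now prove Proposition \ref{class} (ii). The set $\mathcal E$ consists of discontinuities of countably many monotone functions, so it is at most countable.

Let $u'>u$ and $t=(u'-u)/2$, and let $W=\sum\re\bar\phi_x\phi_y$, summed over the edges leaving $B_\ell$. For a fixed exterior, $W$ has mean zero under $\mu^0_{\ell,u'}$, so $\mu^0_{\ell,u'}(e^W)\geq1$. By convexity of the relative entropy, the marginal of $\mu_{u'}^+$ on $B_\ell$ has entropy at most $\mu_{u'}^+(W)\leq C\ell^{d-1}$ relative to $\mu^0_{\ell,u'}$. The entropy inequality and convexity in $t$ give
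\[
t|B_\ell|\mu_{u'}^+(\rho_0^2)\leq C\ell^{d-1}+\log\mu^0_{\ell,u'}\big(e^{t\sum_x\rho_x^2}\big)\leq C\ell^{d-1}+t\sum_{x\in B_\ell}\mu^0_{\ell,u}(\rho_x^2).
\]
Hence $\mu_{u'}^+(\rho_0^2)\leq\mu_u^0(\rho_0^2)$. If $u$ is regular, letting $u'\downarrow u$ shows that Lemma \ref{uniq} applies. By \eqref{G12}, Corollary \ref{limit} and \eqref{dom}, all limit points of $\mu^{\cl,L}(M)$ lie in $[\mu_u^0(M),\mu_u^+(M)]$. This proves the convergence for neutral $M$.

Suppose that $m(u)=0$. Lemma \ref{rw} gives $\mu^+(\phi_xM)\leq\sum_z\mu^0(\phi_x\bar\phi_z)\mu^+(\bar\partial_zM)$. Taking $M=\bar\phi_x$ shows that Lemma \ref{uniq} applies. Induction on the degree shows that $\mu^+$ vanishes on monomials with an excess of factors $\phi$, and hence on all non-neutral ones. Thus $\mu_u^+=\mu_u^0$, and $\mu^0_{\ell,u'}(M)\leq\mu_{u'}^+(M)\leq\mu_u^0(M)$ for $u'>u$. Letting $u'\downarrow u$ and then $\ell\to\infty$, we see that $u$ is regular.

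Finally we recall the Mermin--Wagner argument. Let $f$ be real and finitely supported with $f_0=1$, and put $X=\sum_xf_x\,\partial/\partial\arg\phi_x$. Integration by parts gives $m=\mu^+(\operatorname{Im}\phi_0\cdot XS)$ and $\mu^+((XS)^2)=\mu^+(X^2S)$. Hence $m^2\leq C\sum_{x\sim y}(f_x-f_y)^2$, and for $d=2$ the infimum over $f$ is zero.\qed

\subsection{Proof of Proposition \ref{class} (iii)}
Let $L$ be even and $\hat G(k)=\sum_xe^{-ik\cdot x}\mu^{\cl,L}(\phi_x\bar\phi_0)\geq0$. The infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} states that $\hat G(k)\leq1/\epsilon(k)$ for all $k\neq0$ in the dual torus. For regular $u$, the measures $\Sigma_L=|\Lambda|^{-1}\sum_k\hat G(k)\delta_k$ converge weakly to the measure with Fourier coefficients $\mu^+(\phi_x\bar\phi_0)$. By (i), its atom at $0$ is $m(u)^2$. The infrared bound gives $\Sigma_L(0<|k|<r)\leq Cr^{d-2}$. Therefore $\Sigma_L(\{0\})\to m(u)^2$, which is the first claim, and $\mu^+(\rho_0)\leq m(u)^2+I_d$.

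For $\mu=\mu^{\cl,L}$, \eqref{sd} reads $1=\int\epsilon\,\dd\Sigma_L+\kappa\mu(\rho_0)+u\mu(\rho_0^2)$, and the integral is at most $1$. Lemma \ref{rw} gives $\mu(\rho_0^2)\leq2\mu(\rho_0)^2$. Hence $\mu(\rho_0)\geq-\kappa/(2u)$. This proves the second claim for regular $u$. It extends to all $u$ because $m$ is nonincreasing and regular couplings are dense.\qed

\end{document}
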